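\documentclass{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\medskip$\triangleleft$ {\bf Remark:}}{$\triangleright$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Universality of the Pearcey Process at Cusps of\\ Lozenge Tilings and Square Ice in General Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider uniformly random lozenge tilings and square ice configurations with arbitrary boundary conditions. We prove that at an ordinary cusp of the frozen boundary the level lines converge to the Pearcey process, on the scales $n^{1/2}$ and $n^{1/4}$ and about a deterministic center. The hypotheses are local and concern only the law of large numbers. Cusps are also shown to be stable: closeness to the cusp profile on one scale forces Pearcey statistics at some nearby point. In particular, square ice has a Pearcey point for an open set of macroscopic boundary conditions. No formula for the correlation functions of either model is used. The proof is an improvement of flatness argument, in which the Hahn ensemble and a Gaussian matrix model supply the barriers.
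\end{abstract}

\section{Introduction}
We study the microscopic structure of a random surface near a point where a frozen region ends in a cusp. Two models are treated together. Give $\Z^2$ the oriented edges $(s,z)\to(s+1,z)$ and $(s+1,z+1)\to(s,z)$. A {\em height function} on a finite subgraph is an integer-valued function $h$ that increases by $0$ or $1$ along each edge. These functions are the configurations of {\em square ice}, the six-vertex model with equal weights. If the edges $(s,z+1)\to(s,z)$ are included as well, they are the {\em lozenge tilings}.

An {\em ensemble} is the uniform measure $\PP$ on the height functions of a given subgraph that satisfy $h^-\le h\le h^+$. The obstacles $h^\pm$ are arbitrary functions with values in $\Z\cup\{\pm\infty\}$ for which this set is finite and nonempty. Fixed boundary values on any domain are a special case. A convex region is {\em free} if its vertices carry no obstacle and all lattice edges at them belong to the subgraph.

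In a free region $h$ is nonincreasing in $z$, and it is described by its {\em level lines} $x_i(s):=\max\{z:h(s,z)\ge i\}$. They satisfy $x_i(s+1)-x_i(s)\in\{0,1\}$, and
\begin{equation}\label{eq:rule}
x_{i+1}(s)<x_i(s)\quad\text{(lozenges)},\qquad\quad
x_{i+1}(s+1)\le x_i(s),\quad x_{i+1}(s)<x_i(s+1)\quad\text{(ice)}.
\end{equation}
Arrays with these properties are called {\em admissible}. In both models strictly ordered lines are admissible, and admissible lines are weakly ordered. We call $(i,s)$ a {\em site}, and $s$ the time. A {\em path} is a sequence of sites in which each coordinate changes by at most one at each step. A {\em Gibbs array} is a random admissible array on a rectangle of sites that is uniformly distributed given its values on the boundary of the rectangle.

The elementary facts we need are the following.

\begin{prop}\label{prop:basic}
\begin{enumerate}
\item Condition an ensemble on the boundary values of a rectangle of sites. If the first and last lines of the rectangle lie inside a free region, the result is a Gibbs array.
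\item The uniform law on admissible arrays with given values off a finite set of sites is stochastically increasing in those values. An absent line above or below counts as $+\infty$ or $-\infty$.
\item For events $A,A'$ of an ensemble and an integer $j\ge0$,
\begin{equation}\label{eq:AD}
\PP(A)\,\PP(A')\le\PP\bigl(\{\min(h,h'+j):h\in A,\ h'\in A'\}\bigr).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Statement 1 holds because an admissible change of the inner lines alters $h$ only in the free region. The others follow from Daykin's inequality $|A|\,|B|\le|A\wedge B|\,|A\vee B|$ for subsets of a distributive lattice \cite{AD}; admissible arrays and height functions are closed under minima and maxima. For statement 2, let $A$ consist of the arrays with the lower boundary values that belong to a given increasing event, and let $B$ consist of all arrays with the higher ones. For statement 3, take $B=A'+j$, and note that $\min(h,h'+j)$ and $\max(h-j,h')$ both lie between the obstacles.
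\end{proof}

\subsection{Basic assumptions.}\label{sec:assumptions}
\subsubsection{The cusp profile.}
For $w=v+ir$ with $r\ge0$, set
\begin{equation}\label{eq:param}
t=3v^2-r^2,\qquad y=-\frac2\pi vr^3,\qquad \Phi=tw-w^3=2v(v^2+r^2).
\end{equation}
The map $w\mapsto(t,y)$ is a diffeomorphism of the open upper half-plane onto the complement of the {\em slit} $\{t\ge0,\ y=0\}$. Its Jacobian is at least $r^4$ in absolute value. It maps each of the two closed quadrants homeomorphically onto a closed half-plane. We regard $w$ and $\Phi$ as functions of $(t,y)$, using on the slit the limit from $y>0$. Differentiation gives
\begin{equation}\label{eq:pde}
\Phi_t=v,\qquad\Phi_y=-\frac\pi r,\qquad \cL\Phi:=\Phi_{tt}+\pi^2\Phi_y^{-4}\Phi_{yy}=0,
\end{equation}
and clearly $\Phi(\lambda^2t,\lambda^4y)=\lambda^3\Phi(t,y)$. Across the slit $\Phi$ jumps over the interval $|x|<2(t/3)^{3/2}$. Let $H_*(t,\cdot)$ be the inverse function of $\Phi(t,\cdot)$, equal to zero on this interval. It is locally Lipschitz in $(t,x)$.

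\subsubsection{The ensembles.}
We consider a sequence of ensembles of one of the two models. We assume that a square $[-dn,dn]^2$ is free, and that for some $p\in(0,1)$ and $b>0$, with $\sigma^2=p(1-p)$, the following hold.
\begin{enumerate}
\item In this square $h(\lfloor ns\rfloor,\lfloor nz\rfloor)/n$ converges in probability to a deterministic function $H(s,z)$, and
\begin{equation}\label{eq:blowup}
\lambda^{-4}H\bigl(b\lambda^2t,\ pb\lambda^2t+\sigma\sqrt b\,\lambda^3x\bigr)\to H_*(t,x)\qquad\text{locally uniformly as }\lambda\to0.
\end{equation}
\item For small $s>0$, the quantities $x_0(\lfloor ns\rfloor)/n$ and $x_1(\lfloor ns\rfloor)/n$ converge in probability to deterministic functions
$\gamma_\pm(s)=ps\pm2\sigma b^{-1}(s/3)^{3/2}+o(s^{3/2})$.
\end{enumerate}
The first condition says that the limit shape has an ordinary cusp whose tangent is not a lattice direction. The second says that no level line runs through the frozen region, which the limit shape alone cannot detect. Cusps of the other frozen phases reduce to this case by lattice symmetries.

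\subsection{The goal.}
We wish to find the limiting law of the level lines near the cusp, using nothing about the domain beyond these two laws of large numbers.

\subsection{Motivation.}
Baik, Kriecherbauer, McLaughlin and Miller \cite{BKMM} proved that the discrete sine and Airy kernels are universal for discrete orthogonal polynomial ensembles. Through the Hahn weight they obtained these limits for lozenge tilings of a hexagon. The natural question after their work is whether local statistics of tilings are universal in the domain and in the model. For lozenge tilings, Aggarwal \cite{Agg} settled the bulk in general domains, and Aggarwal and Huang \cite{AH1} settled the smooth part of the frozen boundary for generic polygons. For the six-vertex model with domain wall boundary conditions, convergence to the Airy line ensemble was obtained recently \cite{Liao,SixV}.

The frozen boundary of a hexagon is an ellipse, but that of a general domain has cusps \cite{KO}. There one expects the Pearcey process. It was found in Gaussian matrix models \cite{BH,TW} and in skew plane partitions \cite{OR}, and its one-time law is universal for Wigner-type matrices \cite{EKS}. The work closest to ours is that of Huang, Yang and Zhang \cite{HYZ}. They proved Pearcey universality for lozenge tilings of simply connected polygons, under a technical condition on the limit shape. Their proof starts from optimal concentration estimates for polygons, and ends with an exact formula for nonintersecting Bernoulli walks.

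Square ice has no determinantal structure, and we know of no earlier proof of Pearcey statistics for a vertex model away from the free-fermion point. At a smooth edge, limits can be identified by the characterization of the Airy line ensemble in \cite{AH2}. We know of no such characterization at a cusp. The argument below supplies both the concentration estimates and the identification of the limit.

\subsection{Methodology.}
Near a cusp the level lines are sparse, and they behave like nonintersecting Brownian motions, whose limit shapes solve $\cL\Phi=0$. In a window containing $k$ lines at density $\varrho$, we show that this description is accurate up to a power of $\varrho+1/k$. Such errors are summable over a geometric sequence of windows shrinking to the cusp. There are four steps.
\begin{enumerate}
\item We construct Gibbs arrays that follow $\Phi$, and deduce an approximate maximum principle for the ensemble (\S~\ref{sec:comparison}). Local comparison with hexagons is an idea of Laslier and Toninelli \cite{LT}. Here it is transferred to square ice by a counting argument.
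\item We show that lines close to $\Phi$ are, in a smaller window, closer still to an image of $\Phi$ under the symmetries of Brownian motion (\S~\ref{sec:asymptotics}). This follows Savin's scheme for small perturbation solutions \cite{Savin}. Compactness comes from the planar argument in Serrin's proof of the Harnack inequality \cite{Serrin}. A multiscale analysis of tilings in the bulk appears in \cite{Agg}.
\item We use \eqref{eq:AD} to show that each new window can be chosen deterministically. This is in the spirit of Sheffield's cluster swapping \cite{Shef}.
\item In the last window we trap the lines between two slightly tilted copies of a matrix model (\S~\ref{sec:proofs}). Monotone comparisons of this kind are also the last step in \cite{AH1,HYZ}.
\end{enumerate}

\section{Universal Asymptotic Properties of Level Lines Near a Cusp}
\subsection{The Pearcey process.}
Let $N$ be even, and let $\mathbf A$ be the diagonal matrix with $N/2$ entries $1$ and $N/2$ entries $-1$. Let $\mathbf W(u)$ be a Hermitian Brownian motion with $\mathbb E|W_{jl}(u)|^2=u/N$. Denote by $\mu_1(u)\ge\dots\ge\mu_N(u)$ the eigenvalues of $\mathbf A+\mathbf W(u)$, and set
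\begin{equation}
\cB^N_i(t):=N^{3/4}\mu_{N/2+i}\bigl(1-tN^{-1/2}\bigr).
\end{equation}
Given their values at two times, these are standard Brownian bridges conditioned not to intersect. Up to time inversion this is the model of Tracy and Widom \cite{TW}. They showed that as $N\to\infty$ the point configurations $\{\cB_i^N(t)\}_i$ converge in law, jointly at finitely many times. The limit is the {\em Pearcey process}. It is determinantal, with kernel
\begin{equation}
-\frac{\mathbf 1_{t<t'}}{\sqrt{2\pi(t'-t)}}e^{-\frac{(x-x')^2}{2(t'-t)}}
+\frac1{(2\pi i)^2}\iint\exp\Bigl(\frac{w^4-z^4}4+\frac{t'z^2-tw^2}2-x'z+xw\Bigr)\frac{dz\,dw}{z-w}.
\end{equation}
Here $z$ runs up the imaginary axis, and $w$ runs from $\pm e^{i\pi/4}\infty$ to $0$ and on to $\pm e^{-i\pi/4}\infty$.

\subsection{Frames and flatness.}
A {\em frame} is a collection of real numbers $F=(s_0,z_0,p,T,k)$ with $0<p<1$ and $T,k>0$. We attach to it
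\begin{equation}
X:=\sqrt{p(1-p)kT},\qquad\varrho:=\sqrt{k/T},\qquad\omega:=\varrho+\frac1k .
\end{equation}
In the frame $F$ the site $(i,s)$ has coordinates $t=(s-s_0)/T$ and $y=(i-\frac12)/k$, and an array is represented by
\begin{equation}
G(t,y):=\frac{x_i(s)-z_0-p(s-s_0)}X .
\end{equation}
The {\em window} of $F$ is the region $|s-s_0|\le T$, $|z-z_0-p(s-s_0)|\le10X$. We write $B(\lambda)$ for the rectangle $|t|\le\lambda^2$, $|y|\le\lambda^4$, and also for the set of its sites. The frame $F^\lambda:=(s_0,z_0,p,\lambda^2T,\lambda^4k)$ magnifies $B(\lambda)$ to $B(1)$ and leaves $\Phi$ unchanged.

\begin{definition}[Flatness]
Let $\eps\ge0$, and let $M\ge0$ be an integer. An array is $(\eps,M)$-flat in $F$ if
\[
\Phi(t,y+M/k)-\eps\le G(t,y)\le\Phi(t,y-M/k)+\eps\qquad\text{on }B(1).
\]
\end{definition}

Given a sequence of frames with $k=1$, we say that the level lines {\em converge to the Pearcey process} in these frames if the point configurations $\{G(t,i-\frac12)\}_i$ do so, jointly at any finitely many times $t$ (rounded to lattice times).

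\subsection{Results on universality.}\label{sec:results}
The following theorems hold both for lozenge tilings and for square ice. They are proved in \S~\ref{sec:proofs}.

\begin{theorem}[Universality of the Pearcey process at cusps]\label{thm:main}
Under the assumptions of \S~\ref{sec:assumptions} there are deterministic sequences
\[
s_n=o(n),\qquad z_n=o(n),\qquad p_n\to p,\qquad\tau_n=(b+o(1))\sqrt n
\]
such that the level lines converge to the Pearcey process in the frames $(s_n,z_n,p_n,\tau_n,1)$.
\end{theorem}

This is a consequence of a statement in which no limit shape appears.

\begin{theorem}[Stability of cusps]\label{thm:stable}
For each $p_0>0$ there are $\eps_0,c,C>0$ with the following property. Consider a sequence of ensembles and of frames $(s_0,z_0,p,T,k)$ with free windows, where $p_0\le p\le1-p_0$, $k\to\infty$ and $\varrho\le\eps_0$. Suppose that the level lines are $(\eps,0)$-flat with probability tending to one, where $\eps=\eps_n\le\eps_0$. Then they converge to the Pearcey process in deterministic frames $(s',z',p',\tau,1)$ satisfying
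\begin{equation}\label{eq:drift}
\frac{|s'-s_0|+|z'-z_0|}T+|p'-p|+\Bigl|\frac{\tau\sqrt k}T-1\Bigr|\le C(\eps+\varrho^c)+o(1).
\end{equation}
\end{theorem}

\begin{theorem}[An open set of boundary conditions with a Pearcey point]\label{thm:open}
For each $p_0>0$ there is an $\eps_1>0$ with the following property. Take frames with $p_0\le p\le1-p_0$, $k\to\infty$ and $\varrho\le\eps_1$. Prescribe on the boundary of $B(1)$ any values with $|G-\Phi|\le\eps_1$ that have an admissible extension, and choose the extension uniformly. Then the lines converge to the Pearcey process in suitable deterministic frames.
\end{theorem}

One may take $T=n$ and $k$ a small fixed multiple of $n$ in Theorem~\ref{thm:open}. The lines then have positive density in a domain of size $n$.

\begin{remark}
Lozenge limit shapes solve the complex Burgers equation \cite{KO}, which takes the form $z=s\upsilon-Q(\upsilon)$ in terms of a complex velocity $\upsilon$. When $Q(\upsilon)=q(\upsilon-p)^3+\cdots$ with $q>0$, as at the cusps treated in \cite{HYZ}, expansion gives \eqref{eq:blowup} with $b^2=q\sigma^2$. Theorem~\ref{thm:main} thus covers all domains that approximate such a polygon, however rough their boundaries, provided no line runs through the frozen region. Unlike \cite{HYZ}, we do not give the center explicitly. In this generality that is impossible, since a translation by $o(n)$ preserves the hypotheses.
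\end{remark}

From now on all slopes lie in a fixed compact subinterval of $(0,1)$, on which the constants $c,C$ may depend, and frames with $k\ne1$ have small $\omega$. The map $x_i(s)\mapsto s-x_{1-i}(s)$ preserves \eqref{eq:rule} and exchanges upper and lower bounds, so we usually prove only the upper ones.

We record some consequences of \eqref{eq:param}. First, $\{|w|\le\frac12\}\subset B(1)\subset\{|w|<2\}$, and near $B(1)$ we have $|\Phi|\le7$ and $\Phi_y\le-1$. Second, for fixed $t$,
\begin{equation}\label{eq:doubling}
\text{$r$ increases with $|y|$, and $r|y|^{-1/3}$ decreases with $|y|$.}
\end{equation}
In particular, on each side of the slit $\Phi$ is locally H\"older continuous in $y$ with exponent $2/3$.

\section{Comparison Arrays}\label{sec:comparison}
\subsection{Thin bundles of lines.}
We use two standard facts about a uniform bridge with steps in $\{0,1\}$ and length at most $L$. It deviates from its chord by more than $A$ with probability at most $Ce^{-cA^2/L}$. For $d\ge C$, it stays within $d$ of its chord with probability at least $e^{-C(1+L/d^2)}$.

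\begin{lemma}\label{lem:bundle}
Let $L\ge Cm$, and let $\ell$ be an affine function. Consider at most $m$ lines on a time interval of length at most $L$. Let them be uniformly distributed given their endpoints, the line above them and the line below them (either may be absent). If the endpoints and the line below are at most $\ell$, then with probability at least $1-e^{-\sqrt m}$ all the lines are at most $\ell+C\sqrt{mL}$.
\end{lemma}

\begin{proof}
Suppose there are $j\le m$ lines, and put $d=\lceil\sqrt{L/j}\,\rceil$. By monotonicity we may remove the line above, and raise the endpoints of the $i$th line to $\lceil\ell\rceil+4(j+1-i)d$. Independent bridges with these endpoints all stay within $d$ of their chords with probability at least $e^{-Cj^2}$, and they are then admissible.

Let $A_j=C_1\sqrt L\,(jm)^{1/4}$. If an admissible array has its line number $\lceil j/2\rceil$ above $\ell+A_j$ somewhere, then each of the first $\lceil j/2\rceil$ bridges deviates from its chord by $A_j/2$. For large $C_1$ the conditional probability of this is at most
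\[
e^{Cj^2}\bigl(Ce^{-cC_1^2\sqrt{jm}}\bigr)^{j/2}\le e^{-2j\sqrt m}.
\]
Now condition on that line in the original array, and repeat with the fewer than $j/2$ lines above it and with $\ell+A_j$ in place of $\ell$. The displacements add up to at most $C\sqrt{mL}$, and the probabilities to at most $e^{-\sqrt m}$.
\end{proof}

An $(\eps,M)$-flat array may have $M$ lines in the wrong place in the frozen region. The next lemma rules this out.

\begin{lemma}\label{lem:stray}
Let the window of $F$ be free, and let $1\le M\le k/100$ and $\eps\le1$. Outside an event of probability $2ke^{-\sqrt M}$, the following holds. If the lines are $(\eps,M)$-flat and $|G-\Phi|\le\frac1{10}$ on the right side of $B(1)$, then $|G-\Phi|\le\eps+C\sqrt{M/k}$ on $B(\frac12)$.
\end{lemma}

\begin{proof}
The function $\gamma(t):=\Phi(t,0)=-2(t_+/3)^{3/2}$ is concave. For $t_1\in[0,\frac14]\cap k^{-1}\Z$, let $\ell$ be its tangent line at $t_1$, raised by $\eps+4M/k$. Under the stated conditions, line $M+1$ lies below $\ell$ for $|t|\le1$. Line $1$ lies below $\ell$ at the left end, where $r\ge1-o(1)$. It also does so at the right end, because $\ell(1)\ge\gamma(1)+0.12$.

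By Lemma~\ref{lem:bundle} and a union bound over $t_1$, line $1$ lies below $\gamma+\eps+C\sqrt{M/k}$ for $|t|\le\frac14$. This bounds the lines $1,\dots,M$. For the other lines the shift by $M/k$ does not cross the slit. In both cases H\"older continuity gives the claim.
\end{proof}

\subsection{The hexagon.}
Let $\chi:[0,1]\to[-2,2]$ be the decreasing quantile function of the semicircle law. It satisfies $\chi'=-2\pi/\sqrt{4-\chi^2}$, and hence $\chi''=\chi\chi'^4/(4\pi^2)$.

\begin{lemma}\label{lem:hex}
Let $N,L,J$ be integers, let $p=J/L$, and suppose that $\delta:=1/N+\sqrt{N/L}$ is small. Put $I=[L/5,4L/5]\cap\Z$ and $\varsigma(s)^2=Np(1-p)s(L-s)/L$. In either model there is a Gibbs array of $N$ lines on $I$ such that, with probability at least $1-e^{-N^{1/3}}$,
\begin{equation}\label{eq:hex}
|x_i(s)-ps-\varsigma(s)\chi(i/N)|\le C\delta^{1/6}\sqrt{NL}\qquad\text{for $s\in I$ and $N/5\le i\le4N/5$.}
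\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a uniform family of strictly ordered lines from $\xi_i(0)=-i$ to $\xi_i(L)=J-i$, that is, a lozenge tiling of a hexagon. Let $\Delta(\xi)=\prod_{i<j}(\xi_i-\xi_j)$. The number of ways to reach positions $\xi$ at time $s$, and the number of ways to continue from them, are proportional to
\begin{equation}\label{eq:stars}
\Delta(\xi)\prod_i\binom{s+N-1}{\xi_i+N}\qquad\text{and}\qquad\Delta(\xi)\prod_i\binom{L-s+N-1}{J-1-\xi_i}.
\end{equation}
Their product is the associated Hahn ensemble; see \cite[\S~4]{Joh} and \cite[\S~3.3]{BKMM}. The lines $\xi_i+i$ are uniform among weakly ordered lines from $0$ to $J$. Let $x$ be their restriction to $I$, conditioned on being admissible. Given its endpoints, $x$ is uniform.

{\em The cost of the conditioning.} Let $\zeta$ be a strictly ordered array on $I$ that stays within $C\sqrt{NL}$ of $ps$. We compare the probabilities that $\xi$ equals $(\zeta_i-i)$ and $(\zeta_i)$ on $I$. By \eqref{eq:stars} only the two ends of $I$ matter. Replacing $\zeta_i$ by $\zeta_i-i$ increases both Vandermonde factors. It multiplies the $i$th binomial coefficient by $(\frac p{1-p})^ie^{O(\delta i)}$ at the left end, and by $(\frac{1-p}p)^ie^{O(\delta i)}$ at the right end. The ratio of the probabilities is therefore at least $e^{-C\delta N^2}$. By Lemma~\ref{lem:bundle}, such arrays $\zeta$ carry at least half of the law of $\xi$. Hence the conditioning has probability at least $\frac12e^{-C\delta N^2}$.

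{\em One time.} Fix $s\in I$ and use the variable $\beta=(\xi-ps)/\varsigma(s)$. Write the product of the two binomial coefficients as a constant times $e^{-NV_N(\beta)}$. By Stirling's formula, $V_N''\ge2c_*$ for some $c_*\in(0,\frac12)$, and $V_N=\beta^2/2+O(\delta)$ in $C^1[-4,4]$. Let $V$ be the $C^1$ function equal to $\beta^2/2$ on $[-3,3]$, with $V''=c_*$ elsewhere. Then $V(\beta+O(\delta))\le V_N(\beta)+C\delta$ everywhere.

The equilibrium measure of the continuous ensemble with density proportional to $\Delta^2e^{-N\sum V(\beta_i)}$ is the semicircle law. For large $N$ all its points lie in $[-\frac52,\frac52]$ with probability at least $\frac12$ \cite[\S~2]{BG}. By the concentration theorem of \cite{MMS}, its empirical measure is at $W_1$-distance more than $\vartheta$ from the semicircle law with probability at most $e^{-c\vartheta^2N^2}$, for all $\vartheta\ge C\sqrt{(\log N)/N}$.

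We transfer this bound to $\xi(s)$. The mean of $\Delta$ over $\xi+[0,1]^N$ is $\Delta(\xi)$, so $\Delta(\xi)^2$ is at most the mean of $\Delta^2$. This bounds each sum by the corresponding integral, up to a factor $e^{C\delta N^2}$. For the normalization we use the map $(e_i)\mapsto(\lfloor e_i\rfloor-i)$ on ordered real vectors. It does not decrease $\Delta$, it moves each $\beta_i$ by $O(\delta)$, and its fibres have volume at most one. So the full sum is at least $\frac12e^{-C\delta N^2}$ times the full integral.

Take $\vartheta=\delta^{1/3}$. Even after the conditioning, the empirical measure is within $2\delta^{1/3}$ of the semicircle law except with probability $e^{-c\delta^{2/3}N^2}$. The distance $W_1$ is the $L^1$ distance of the quantile functions. These are monotone, and $\chi$ is Lipschitz away from $0$ and $1$. This gives \eqref{eq:hex} at time $s$.

{\em All times.} Apply the above on a grid in $I$ with mesh of order $\delta^{1/2}L$. Between grid times the chord of a line with $N/5\le i\le4N/5$ has slope $p+O(\delta^{1/2})$. Lemma~\ref{lem:bundle}, applied to the lines $i,\dots,N$, shows that line $i$ exceeds its chord by at most $C\delta^{1/4}\sqrt{NL}$. The lower bound is symmetric. A union bound finishes the proof.
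\end{proof}

In a frame, the limit shapes of hexagons are the functions
\begin{equation}\label{eq:W}
W(t,y)=b_0+b_1t+S(t)\,\chi\Bigl(\frac{y-y_0}{\mathsf m}\Bigr),\qquad S(t)^2=\frac{\mathsf m}D(t-t_-)(t_-+D-t).
\end{equation}
Since $S''=-\mathsf m^2/(4S^3)$, they solve $\cL W=0$. {\em They realize every second-order Taylor polynomial that satisfies this equation at a point and has $W_y<0$.} To see this, put $\kappa=\mathsf m/S^2$ and $u=(t-t_-)/D$ at the point. Then
\begin{equation}\label{eq:jets}
\frac{W_{ty}}{W_y}=\kappa\Bigl(\frac12-u\Bigr),\qquad W_{tt}W_y=\frac\kappa4\chi|\chi'|,\qquad W_y=\frac{\chi'}{\kappa S},\qquad D=\frac1{\kappa u(1-u)}.
\end{equation}
Choose $\kappa=1+4|W_{ty}/W_y|+4|W_{tt}W_y|$. The first relation determines $u\in[\frac14,\frac34]$, and the second determines $(y-y_0)/\mathsf m\in[\frac14,\frac34]$. The last two determine $S$, $\mathsf m$ and $D$. Finally $b_0$ and $b_1$ match $W$ and $W_t$, and the equation determines $W_{yy}$.

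\subsection{The matrix model.}
\begin{lemma}\label{lem:matrix}
Let $\theta>0$, let $k\ge k(\theta)$, and put $N=2\lceil k\rceil^8$.
\begin{enumerate}
\item With probability at least $1-k^{-11}$,
\[
|\cB_i^N(t)-\Phi(t,i-\tfrac12)|\le\frac{k^\theta}{r(t,i-\frac12)}\qquad\text{for $|i|\le2k$ and $|t|\le\sqrt k$.}
\]
\item For an affine function $\ell(t)$ there are Gibbs arrays of $N$ lines which, in the frames $(s_0,z_0,p,\tau,1)$, converge in law to $\cB^N+\ell$ in the uniform norm on $|t|\le\sqrt k$ as $\tau\to\infty$. The convergence is uniform in $p$, and for $k$ and $\ell$ in bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
The limiting density $\rho$ of $\mathbf A+\mathbf W(u)$ is even. Its value at $E$ is $1/\pi$ times the largest imaginary part of a root $g$ of Pastur's equation $g((E-ug)^2-1)=E-ug$. Put $\lambda^4=k/N$, $g=-\lambda w$, $E=\lambda^3x$ and $u=1-\lambda^2t$. For bounded $t$ and $x$ the equation becomes $w^3-tw+x=0$, with errors $O(\lambda^2)$ in the coefficients. The roots move by $O(\lambda^{2/3})=O(k^{-7/6})$. So in the range of statement 1, the counting function of $N\rho$ differs by $o(1)$ from the one given by $H_*$.

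Let $E$ be interior to the support of $\rho$, and let $[E-e,E+e]$ have mass $1/N$. The rigidity theorem \cite[Corollary 2.6]{EKS} states that the eigenvalue of rank $\lceil N\int_{-\infty}^E\rho\rceil$, counted from below, is within $N^{\theta'}e$ of $E$ except with probability $O(N^{-A})$, for all $\theta',A>0$. Its hypotheses hold uniformly for $\frac12\le u\le2$, because the solution of the Dyson equation takes only two values, whose mean square modulus is at most $1/u$.

We apply this at the quantile corresponding to $y=i-\frac12$. In the units of $\cB^N$, this quantile lies between $\Phi(t,y\pm\frac14)$, and $e\le C/r(t,y)$ by \eqref{eq:doubling}. A union bound over $i$ and over times of mesh $N^{-10}$, with Weyl's inequality in between, proves statement 1.

For statement 2, round the endpoints of $\cB^N+\ell$ to the lattice and join them by uniform admissible lines. This is possible with probability tending to one; otherwise use any Gibbs array. Independent lattice bridges converge to Brownian bridges. Admissibility lies between strict and weak ordering. For Brownian bridges with distinct ordered endpoints these two events have the same positive probability, so the conditioned laws converge. The argument applies along any convergent sequence of parameters, which gives the uniformity.
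\end{proof}

\subsection{Arrays that follow the cusp profile.}
\begin{prop}\label{prop:barrier}
There is a constant $c_1\in(0,\frac12)$, and for $\theta,K>0$ there are $k(\theta)$ and $\varrho(\theta,K)>0$, with the following property. Suppose that either
\begin{equation}\label{eq:permitted}
\text{\rm(a) }\ m\ge k\omega^{c_1},\qquad\text{or}\qquad\text{\rm(b) }\ m\ge k^\theta,\quad k(\theta)\le k\le K,\quad\varrho\le\varrho(\theta,K).
\end{equation}
Then some Gibbs array on $B(1)$ is $(0,m)$-flat with probability at least $1-k^{-10}$. In case {\rm(a)} one may take the boundary values obtained by rounding $\Phi$.
\end{prop}

\begin{proof}
In case (b) we use Lemma~\ref{lem:matrix} with $\theta/2$ and $\ell=0$. By \eqref{eq:doubling}, a shift of $i$ by $m$ changes $\Phi(t,i-\frac12)$ by at least $cm^{2/3}/r$, which is much larger than the error there.

Consider case (a). Rounding $\Phi$ on all of $B(1)$ gives a strictly ordered array, so the boundary values have admissible extensions. Let $\eta=\omega^{c'}$, with $c'$ to be chosen. Call a quantity {\em moderate} if it is at most $\eta^{-C}$ with $C$ independent of $c'$. For sites of $B(1)$ and $|e|\le10\eta$, set
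\[
\Theta(t,y,e):=G(t,y)-\Phi(t,y-10\eta+e)-\frac{e^2}{\eta^2}+\eta t^2.
\]
On the boundary $\Theta\le2\eta$. It suffices to show that $\Theta\le3\eta$ everywhere with high probability, since then $G(t,y)\le\Phi(t,y-13\eta)$.

Suppose that the maximum exceeds $3\eta$ and is attained at $(t_*,y_*,e_*)$. Then $|e_*|<10\eta$, since $|\Phi|\le7$. The point $(t_*,y_*-10\eta+e_*)$ is not on the slit, because there the right derivative of $\Phi$ in $y$ is $-\infty$. Differentiating in $e$ gives $\pi/r\le20/\eta$ at this point. Define
\[
g(t,y):=\Phi(t,y-10\eta+e_*)-\eta t^2+\text{const},\qquad g(t_*,y_*)=G(t_*,y_*).
\]
Then $G\le g$ on $B(1)$, and $G\le g-\eta$ on its boundary. Within a distance $\eta^C$ of $(t_*,y_*)$ the function $g$ has moderate derivatives up to order three, $g_y\le-1$, and $\cL g=-2\eta$.

By \eqref{eq:jets} there is a function \eqref{eq:W} with the same value and gradient as $g$ at $(t_*,y_*)$, whose Hessian there is larger by $2\eta/(1+\pi^2g_y^{-4})\ge\eta/6$ times the identity. Its parameters, together with $1/\mathsf m$ and $1/D$, are moderate. Take a rectangle whose sides are at distance between $d$ and $2d$ from $(t_*,y_*)$, where $d$ is a large fixed power of $\eta$, and intersect it with $B(1)$. On the boundary of the resulting rectangle $G\le W-\eta d^2/100$, while $G=W$ at an inner site.

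We may take the rectangle from a grid of mesh $d$. We may also replace $W$ by a member of a fixed family of moderate size, at the cost of an error $\eta d^2/1000$. For each such $W$, Lemma~\ref{lem:hex} with $N=\lfloor\mathsf mk\rfloor$ and $L=\lfloor DT\rfloor$ gives a Gibbs array that stays within $\eta^{-C}\omega^{1/6}$ of $W$ on the rectangle, except with probability $e^{-N^{1/3}}$. (Its slope is $p+O(\varrho\eta^{-C})$, and the resulting change in $p(1-p)$ is within this error.) For small $c'$ the error is below $\eta d^2/1000$, and $N^{1/3}\ge k^{1/4}$.

Lower this array by the lattice distance nearest to $\eta d^2/200$. By monotonicity, the event found in the previous paragraphs has probability at most $2e^{-k^{1/4}}$ for each rectangle and each $W$. A union bound gives the claim, with $c_1=c'/2$.
\end{proof}

\subsection{An approximate maximum principle.}
For $a=(a_0,\dots,a_4)$ with $|a|\le\frac1{10}$, set
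\begin{equation}
\Phi_a(t,y):=a_1+a_3t+\sqrt{1+a_4}\;\Phi\Bigl(\frac{t-a_2}{1+a_4},\,y-a_0\Bigr).
\end{equation}
From \eqref{eq:param} and \eqref{eq:pde},
\begin{equation}\label{eq:linear}
\Phi_a=\Phi+\frac1r\Bigl[\pi a_0+\Im\Bigl(a_1w-\frac{a_2}2w^2+a_3w^3-\frac{a_4}2w^4\Bigr)\Bigr]+o(|a|).
\end{equation}
This holds locally uniformly off the slit. If $a_0=0$ it holds uniformly on bounded sets, because $\Phi_t$ is continuous on each closed half-plane. We also define the frame
\[
F_a:=\bigl(s_0+a_2T,\ z_0+pa_2T+(a_1+a_2a_3)X,\ p+a_3X/T,\ (1+a_4)T,\ k\bigr).
\]
If $a_0=0$, the profile $\Phi$ of $F_a$, written in the coordinates of $F$, is $\Phi_a+O(\varrho|a|)$.

\begin{definition}[Regularity]
An array is $m$-regular in $F$ if for every $|a|\le\frac1{10}$ the following holds. Each site of $B(1)$ at which $G>\Phi_a(t,y-m/k)$ is joined to the boundary of $B(1)$ by a path on which $G>\Phi_a(t,y+m/k)$. The same is required with both inequalities and the sign of $m$ reversed.
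\end{definition}

\begin{prop}\label{prop:regular}
After an adjustment of $c_1$, $k(\theta)$ and $\varrho(\theta,K)$, the following holds for each ensemble and each frame with a free window. If $m$ satisfies \eqref{eq:permitted}, then
\[
\PP\bigl(|G|\le9\text{ on the boundary of $B(1)$, and the lines are not $m$-regular}\bigr)\le1/k.
\]
\end{prop}

\begin{proof}
Condition on the boundary values, so that $x$ is a Gibbs array. Let $\hat a\in k^{-1}\Z^5$. Apply Proposition~\ref{prop:barrier} in the frame $(F_{\hat a})^2$, and shift the labels by $k\hat a_0$. This gives a Gibbs array $x'$, which we take independent of $x$, and two deterministic functions $\Psi^-\le\Psi^+$ such that $\Psi^-\le G'\le\Psi^+$ on $B(1)$ except with probability $k^{-10}$. Since $H_*$ is Lipschitz, changing $a$ by $O(1/k)$, or the profile by $O(\varrho)$, costs an index shift $O(1+\varrho k)$. With the constants adjusted, we therefore have
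\[
\Phi_a(t,y+m/k)\le\Psi^-\le\Psi^+\le\Phi_a(t,y-m/k)\qquad\text{whenever }|a-\hat a|\le3/k.
\]

Let $\mathcal C$ be the set of sites joined to the boundary by a path on which $x>x'$. Let $\mathcal S$ be the set of inner sites that are neither in $\mathcal C$ nor adjacent to it. Changing the two arrays on $\mathcal S$ does not change $\mathcal C$. Hence, given $\mathcal S$ and the values off $\mathcal S$, both arrays are uniform on $\mathcal S$. At the sites adjacent to $\mathcal S$ we have $x\le x'$. By monotonicity, $G\le\Psi^+$ on $\mathcal S$ except with probability $k^{-10}$.

Outside the two exceptional events, a site with $G>\Psi^+$ is not in $\mathcal S$ and has $x>x'$. It therefore lies in $\mathcal C$, and $G>\Psi^-$ on $\mathcal C$. A union bound over the $O(k^5)$ values of $\hat a$ completes the proof.
\end{proof}

\section{Asymptotic Analysis}\label{sec:asymptotics}
\subsection{Linearization about the cusp profile.}
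Let $\mathcal U$ be the set of functions $u=r^{-1}\Im\varphi(w)$ with $|u|\le1$, where $\varphi$ is holomorphic for $|w|<\frac12$ and real on the real axis. These functions are real-analytic in the disc, and $\mathcal U$ is compact for locally uniform convergence. Replacing $\varphi$ by its Taylor polynomial of degree four changes $u$ by at most $C|w|^4$ for $|w|\le\frac15$.

Given $\eps,M,m$, put $M'=M+2m$ and $\Phi^u=\Phi+\eps u(w)$. We say that an array {\em follows $u$ within $\eta$} if
\begin{equation}\label{eq:follows}
\Phi^u(t,y+M'/k)-\eta\eps\le G(t,y)\le\Phi^u(t,y-M'/k)+\eta\eps\qquad\text{on }B(\tfrac1{10}).
\end{equation}

\begin{lemma}\label{lem:linear}
Consider a sequence of frames and of deterministic arrays that are $(\eps,M)$-flat and $m$-regular, with $m\ge1$, $\eps\to0$ and $(M+m)/k=o(\eps)$. Along a subsequence, $(G-\Phi)/\eps$ converges to some $u\in\mathcal U$, locally uniformly in $D_+:=\{|w|<\frac12,\ r>0\}$. For each $\eta>0$ the arrays of this subsequence eventually follow $u$ within $\eta$.
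\end{lemma}

\begin{proof}
We regard $f:=r(G-\Phi)/\eps$ as a function of $w$ on the sites. On compact subsets of $D_+$ we have $|f|\le r+o(1)$, the sites become dense, and the steps of a path have length $o(1)$. If two paths cross there, they contain sites on the same line at times differing by at most one. The values of $f$ at these sites differ by $o(1)$, because $X\ge k$.

{\em Step 1: the maximum principle.} We claim the following for each compact $\mathsf K\subset D_+$ and each $\psi$ harmonic near $\mathsf K$.
\begin{quote}
$(*)$ From each site in $\mathsf K$ there is a path that leaves $\mathsf K$, along which $f-\psi$ stays above its initial value minus $o(1)$. There is another along which it stays below its initial value plus $o(1)$.
\end{quote}
Let $\mathcal P$ be the span of $1,\Im w,\dots,\Im w^4$. For $\psi\in\mathcal P$ the claim follows from regularity and \eqref{eq:linear}, applied to $\psi$ plus a suitable constant. It holds uniformly on bounded subsets of $\mathcal P$.

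For general $\psi$, let $\psi_\eta=\psi-\eta|w|^2$. A real cubic polynomial can have any complex value and derivative at a nonreal point. Hence for each $w_0\in\mathsf K$ some $\psi_0\in\mathcal P$ agrees to second order at $w_0$ with the harmonic function $\psi_\eta+\eta|w-w_0|^2$. Then $\psi_0\ge\psi_\eta+\frac\eta2|w-w_0|^2$ on a disc about $w_0$ whose radius $d$ does not depend on $w_0$. Follow the path for $\psi_0$ from $w_0$ to the boundary of this disc. Along it $f-\psi_\eta$ loses at most $o(1)$, and at its end it has gained $\eta d^2/4$. Since $f$ is bounded, the path leaves $\mathsf K$ after boundedly many repetitions. Letting $\eta\to0$ proves $(*)$.

{\em Step 2: convergence in $D_+$.} Pass to a subsequence along which the graphs of $f$ converge in the sense of Kuratowski. Let $f^*\ge f_*$ be the upper and lower envelopes of the limit set. They are the same for every further subsequence. By $(*)$, $f^*$ is subharmonic and $f_*$ is superharmonic.

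Suppose that $\alpha:=f^*(w_0)>\beta:=f_*(w_0)$. Given $\eta>0$, choose $d$ so that $f_*\ge\beta-\eta$ within distance $6d$ of $w_0$. By $(*)$ there are paths with $f\ge\alpha-o(1)$ that start near $w_0$ and leave the square of half-side $d$ about it. After passing to a subsequence, we can choose Cartesian coordinates $(e_1,e_2)$ centered at $w_0$ in which they cross $[d/2,d]\times[-d,d]$ from left to right. On $\mathsf K=[d/2,d]\times[-d,4d]$ consider the harmonic function
\[
\psi=e^{-2\pi(e_2+d)/d}\sin\bigl(2\pi e_1/d-\pi\bigr)-e^{-10\pi}.
\]
It is at most $1$, it is nonpositive on the vertical sides and on the top, and it is at least an absolute constant $c>0$ on the disc of radius $d/10$ about $(3d/4,2d)$.

A path that starts in this disc and leaves $\mathsf K$ must meet one of those three sides or the crossing. There $f-(\alpha-\beta)\psi\ge\beta-\eta-o(1)$. So $(*)$ gives $f_*\ge\beta-\eta+c(\alpha-\beta)$ on the disc. The mean value inequality for $f_*$ now gives $\beta\ge\beta-\eta+c'(\alpha-\beta)$, with $c'>0$ absolute. This is false for small $\eta$.

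Thus $f^*=f_*$, and $f$ converges locally uniformly to a harmonic function bounded by $r$ in absolute value. By Schwarz reflection the limit is $ru$ with $u\in\mathcal U$.

{\em Step 3: the frozen boundary and the cusp.} Fix $\eta>0$. For $|v_0|\le\frac15$ set
\[
\phi(w):=u(v_0)+\eta+A\bigl(3(v-v_0)^2-r^2\bigr),\qquad\Sigma:=\{|v|<\tfrac25,\ r<r_0\}.
\]
Choose first $A$ large and then $r_0$ small, both independently of $v_0$. We can arrange that $\phi\ge u+\eta/2$ on the top of $\Sigma$, and $\phi\ge2$ on its two vertical sides. Since $r\phi=(u(v_0)+\eta)\Im w+A\Im(w-v_0)^3$, there is an $a=O(\eps)$ with $a_0=0$ such that $\Phi_a=\Phi+\eps\phi+o(\eps)$, uniformly up to the slit.

Attach to each site the point $w(t,y-M/k)$. At each step of a path this point either moves by $o(1)$, or crosses the slit and moves to $-\bar w+o(1)$. The set $\Sigma$ is symmetric under $w\mapsto-\bar w$. So a path from $\Sigma$ to the boundary of $B(1)$ passes within $o(1)$ of the top or of a vertical side of $\Sigma$. At such a site $G<\Phi_a(t,y-M/k)$, by Step 2 on the top and by flatness on the sides.

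Regularity, used with $a_0=(M+m)/k$, therefore gives $G\le\Phi_a(t,y-M'/k)$ at all sites attached to $\Sigma$. For such a site in $B(\frac1{10})$, take $v_0=\Re\, w(t,y-M'/k)$. This gives the upper bound in \eqref{eq:follows}, with $3\eta$ in place of $\eta$. At the remaining sites it follows from Step 2.
\end{proof}

\subsection{Passage to a smaller frame.}
\begin{prop}\label{prop:step}
There are constants $\lambda\in(0,\frac1{40})$, $c_0>0$ and $C$ with the following property. Let $F$ have a free window, let $m$ satisfy \eqref{eq:permitted}, and suppose that
\begin{equation}\label{eq:small}
\eps\le c_0,\qquad\omega\le c_0,\qquad(M+m)/k\le c_0\eps.
\end{equation}
Let $\mathcal F$ be the event that the lines are both $(\eps,M)$-flat and $(c_0,0)$-flat in $F$, and suppose that $\PP(\mathcal F)\ge\frac12$. Then there is a deterministic $a$, with $a_0=0$ and $|a|\le C\eps$, for which the following holds. On $\mathcal F$, outside an event of probability $C/k$, the lines are both
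\[
\bigl(\tfrac14\eps,\ M+2m\bigr)\text{-flat}\qquad\text{and}\qquad\bigl(\tfrac14\eps+C\sqrt{(M+m)/k},\ 0\bigr)\text{-flat}\qquad\text{in the frame }(F_a)^\lambda.
\]
\end{prop}

\begin{proof}
We will choose $\lambda$ small, and then $c_0$ small depending on $\lambda$. Put $\eta=\lambda^4$, and let $\|\cdot\|$ be the supremum norm over the image of $B(\frac1{10})$ in the $w$-plane. Let $u_1,\dots,u_q$ be an $\eta/2$-net of $\mathcal U$. Let $A_l\subset\mathcal F$ be the event that the lines are $m$-regular and follow $u_l$ within $\eta$. If $c_0$ is small, every $m$-regular element of $\mathcal F$ lies in some $A_l$; otherwise a sequence of exceptions would contradict Lemma~\ref{lem:linear}. By Proposition~\ref{prop:regular}, one of these events, say $A_1$, has probability at least $1/(4q)$.

We claim that for small $c_0$,
\begin{equation}\label{eq:oneclass}
\PP(A_l)\,\PP(A_{l'})\le1/k\qquad\text{whenever }\|u_l-u_{l'}\|>4\eta.
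\end{equation}
Exchanging $l$ and $l'$ if necessary, fix a point $w_*$ of $B(\frac1{10})$ with $r_*=\Im w_*>0$ at which $u_l-u_{l'}>4\eta$. Let $j=\lfloor\eta r_*\eps k/\pi\rfloor$. For $h\in A_l$ and $h'\in A_{l'}$, the lines of $\min(h,h'+j)$ are $\tilde x_i=\min(x_i,x'_{i-j})$. They lie between $\min(x,x')$ and $x$, so they belong to $\mathcal F$.

We show that they are not $m$-regular. Suppose they were, along a sequence with $c_0\to0$. Lemma~\ref{lem:linear} gives limits $u,u',\tilde u\in\mathcal U$ for the three arrays. Since $\Phi_y=-\pi/r$,
\[
\tilde u=\min\bigl(u,\ u'+\eta r_*/r\bigr)\qquad\text{in }D_+.
\]
For small $r$ this says $\tilde u=u$, and by analyticity $\tilde u=u$ everywhere. But at $w_*$ we have $u-u'>2\eta$, and so $\tilde u<u$. This contradiction, with \eqref{eq:AD} and Proposition~\ref{prop:regular}, proves \eqref{eq:oneclass}.

It follows that on $\mathcal F$, outside an event of probability $C/k$, the lines follow $u_1$ within $5\eta$. By \eqref{eq:linear} we can choose $a$ to reproduce the Taylor polynomial of degree four belonging to $u_1$. For small $c_0$, the profile of $F_a$ then differs from $\Phi^{u_1}$ by at most $C\lambda^4\eps$ on $B(4\lambda)$, with $C$ independent of $\lambda$. The rectangle $B(1)$ of $(F_a)^{2\lambda}$ lies in $B(3\lambda)$, and passing to that frame multiplies errors by at most $\lambda^{-3}$. So for small $\lambda$ the lines are $(\eps/32,M+2m)$-flat in $(F_a)^{2\lambda}$. For small $c_0$ they are also $(\frac1{10},0)$-flat there.

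Apply Lemma~\ref{lem:stray} in this frame. Its exceptional probability is at most $1/k$, by \eqref{eq:permitted}. Passing to $(F_a)^\lambda$ multiplies errors by $8$ and gives both conclusions.
\end{proof}

The new window lies inside the old one, so the proposition can be iterated. In each step $k$ is multiplied by $\lambda^4$, and $\varrho$ by $\lambda(1+O(\eps))$. The slope $p$ and the logarithm of $T/\sqrt k$ change by $O(\eps)$, and the center moves by $O(\eps T)$.

\section{Universality: Proofs of Theorems Stated in \S~\ref{sec:results}}\label{sec:proofs}
\subsection{Descent to the microscopic scale. Proof of Theorem~\ref{thm:stable}.}
Let $K=K_n\to\infty$ slowly. In the frames with $k\le K$ constructed below, $\varrho$ is at most $C(K/k_{\rm in})^{1/4}$ and $T/\sqrt k$ is at least $\sqrt{k_{\rm in}}$, where $k_{\rm in}\to\infty$ is the initial value of $k$. We may therefore require three things:
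\begin{itemize}
\item $\varrho\le\varrho(\theta,K)$ in these frames, for the constant $\theta$ fixed below;
\item the L\'evy--Prokhorov distance in statement 2 of Lemma~\ref{lem:matrix} is at most $1/K$, for $k\le K$ and for $\ell$ with coefficients at most one;
\item the initial flatness fails with probability at most $1/K$.
\end{itemize}

\subsubsection{Frames with more than $K$ lines.}
We apply Proposition~\ref{prop:step} with $M=0$ and $m=\lceil k\omega^{c_1}\rceil$, and keep its second conclusion. Let $\omega_j$ be the value of $\omega$ in the $j$th frame, and set
\[
\eps^{(0)}=\eps+\omega_0^{c_1/3},\qquad\eps^{(j+1)}=\tfrac14\eps^{(j)}+\omega_j^{c_1/3}.
\]
The values of $\varrho$ decrease geometrically, and those of $1/k$ increase geometrically. As long as $k>K$ we therefore have
\begin{equation}\label{eq:sum}
\sum_j\eps^{(j)}\le C\bigl(\eps+\varrho_{\rm in}^{c_1/3}+K^{-c_1/3}\bigr).
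\end{equation}
Consecutive values of $\omega_j$ are comparable. Hence for small $\eps_0$ the conditions \eqref{eq:small} hold at every step, and the slopes stay in $[p_0/2,1-p_0/2]$. By induction the lines are $(\eps^{(j)},0)$-flat in the $j$th frame, outside events of total probability $O(1/K)$.

We stop at the first frame with $k\le K$. Its flatness parameter $\eps_*$ tends to zero and is at least $K^{-1/4}$.

\subsubsection{Frames with at most $K$ lines.}
Now take $m=\lceil K^\theta\rceil$ with $\theta\le\frac14$, and use case (b) of \eqref{eq:permitted}. After $l$ further steps the lines are $(4^{-l}\eps_*,2lm)$-flat. By the second conclusion of Proposition~\ref{prop:step} they are also $(c_0,0)$-flat.

We stop at the first $l$ for which the last condition in \eqref{eq:small} fails. At step $l$ the number $k$ is comparable to $\lambda^{4l}K$, so we stop when $l$ is of order $\log K$, with constants depending only on $\lambda$. The condition held one step earlier, which gives $k\ge c4^l\ge K^{c_2}$ for some $c_2>0$ independent of $\theta$. We fix $\theta=c_2/50$.

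Let $F$ be the last frame, write $k=R^4$ and $M=2lm$, and note that $M\le R^{1/10}$. The flatness parameter is at most $CM/R^4$, by the stopping rule. The frame asserted in the theorem is $F^{1/R}$, and \eqref{eq:drift} follows from \eqref{eq:sum}.

Denote the lines in $F^{1/R}$ by $\cX_i(t)$, and put $y=i-\frac12$. Except with probability $O(R^{-4})$ we have, for $|y|\le R^4$ and $|t|\le R^2$,
\begin{equation}\label{eq:rigid}
\Phi(t,y+M)-\frac{CM}R\le\cX_i(t)\le\Phi(t,y-M)+\frac{CM}R,\qquad|\cX_i(t)-\Phi(t,y)|\le CR\sqrt M.
\end{equation}

\subsubsection{Identification of the limit.}
Consider the rectangle $|y|\le R^4$, $-R^{2/3}\le t\le R^2$, and the affine function
\[
\ell(t):=R^{-5/6}\bigl(t+2R^{2/3}\bigr).
\]
Let $\cY^\pm$ be the Gibbs arrays of Lemma~\ref{lem:matrix} that approximate $\cB^N\pm\ell$, for $k=R^4$.

On the left side of the rectangle and on its first and last lines, $r\ge cR^{1/3}$. So by \eqref{eq:rigid} and Lemma~\ref{lem:matrix}, both $\cX$ and $\cB^N$ are within $CMR^{-1/3}$ of $\Phi$ there, while $\ell\ge R^{-1/6}$. On the right side both are within $CR\sqrt M$ of $\Phi$, while $\ell\ge R^{7/6}$. Since $M\le R^{1/10}$, the three arrays are ordered on the boundary except with probability $O(R^{-4})$. By Proposition~\ref{prop:basic} they can be coupled so that, with the same exception,
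\begin{equation}\label{eq:trap}
\cY^-\le\cX\le\cY^+\qquad\text{on the whole rectangle.}
\end{equation}

Fix a time $t$ and a Lipschitz function $g$ supported in $[-A,A]$. Let $\phi(x)=\max(-A,\min(x,A))$ and $Z^\pm=\sum_{|i|\le2M}\phi(\cY_i^\pm(t))$. The laws of $\cY^\pm$ are within $1/K$ of those of $\cB^N\pm\ell$, so
\[
\mathbb E(Z^+-Z^-)\le CM\bigl(R^{-1/6}+K^{-1}\bigr)\to0.
\]
The event on which \eqref{eq:trap} fails contributes $O(MR^{-4})$ to this mean, and elsewhere $Z^+\ge Z^-$. Hence $Z^+-Z^-\to0$ in probability.

Because $M\to\infty$, with probability tending to one no line of $\cX$ or $\cY^+$ with $|i|>2M$ meets $[-A,A]$ at time $t$. When this and \eqref{eq:trap} hold,
\[
\Bigl|\sum_ig(\cX_i(t))-\sum_ig(\cY_i^+(t))\Bigr|\le{\rm Lip}(g)\,(Z^+-Z^-).
\]
In the same way, replacing $\cY^+$ by $\cB^N$ changes the sum by $O(M(R^{-1/6}+K^{-1}))$, with probability tending to one. These estimates hold in one coupling for any finite collection of times and test functions. Since $\cB^N$ converges to the Pearcey process, so does $\cX$. \qed

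\subsection{Cusps of a limit shape. Proof of Theorem~\ref{thm:main}.}
Consider the frames $(0,0,p,b\lambda^2n,\lambda^4n)$, for which $X=\sigma\sqrt b\,\lambda^3n$ and $\varrho=\lambda/\sqrt b$. Height functions and level lines are Lipschitz, so the convergence assumed in \S~\ref{sec:assumptions} is uniform.

Let $\eta>0$, and take $\lambda$ small. With probability tending to one, $|h/k-H_*|\le\eta$ in the window, and so the lines are $(0,\lceil3\eta k\rceil)$-flat. By H\"older continuity this gives $|G-\Phi|\le C\eta^{2/3}$, except where the shift in $y$ crosses the slit. The missing bounds are upper bounds for the lines $i\ge1$ and lower bounds for the lines $i\le0$, with $|y|\le4\eta$ and $t>0$. They follow from the assumption on $x_0$ and $x_1$.

Thus the lines are $(\eps,0)$-flat with probability tending to one, where $\eps\to0$ as $\lambda\to0$. Let $\lambda=\lambda_n\to0$ slowly, and apply Theorem~\ref{thm:stable}. Since $T/\sqrt k=b\sqrt n$, the estimate \eqref{eq:drift} gives the stated form of the frames. \qed

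\subsection{Boundary values near the cusp profile. Proof of Theorem~\ref{thm:open}.}
Prescribing lines on the boundary of $B(1)$ amounts to placing obstacles on the height function, so the array is an ensemble. The first and last lines satisfy $|G|>2$ for $|t|\le\frac14$, and therefore the window of $F^{1/2}$ is free.

By monotonicity the array lies between two vertical translates of the array in case (a) of Proposition~\ref{prop:barrier}. It is thus $(2\eps_1,\lceil k\omega^{c_1}\rceil)$-flat with probability tending to one. The proof of Lemma~\ref{lem:stray} applies to any Gibbs array on $B(1)$. It shows that the lines are $(16\eps_1+C\omega^{c_1/2},0)$-flat in $F^{1/2}$, with probability tending to one. For small $\eps_1$, Theorem~\ref{thm:stable} applies. \qed

\end{document}
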